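\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem*{claim*}{Claim}

\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}
\newcommand{\K}{\mathbb K}
\newcommand{\M}{\mathcal M}
\newcommand{\Oo}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\aclK}{\acl_{\K}}
\newcommand{\ba}{\mathbf a}

\title{Zilber's trichotomy for arbitrary structures interpretable in algebraically closed valued fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
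\maketitle

\begin{abstract}
Let $\K$ be an algebraically closed valued field of any characteristic and let $\M$ be any structure interpretable in $\K$. We prove that $\M$ interprets an infinite field if and only if it interprets a big family of curves, and that it then interprets $K$ or its residue field. No minimality, stability or exchange is assumed. The structure may live on any imaginary sort and may have infinite rank.
\end{abstract}

\section{Introduction and general facts}

\subsection{Introduction}

A field can be read off from the incidence relation between the points and the lines of its plane \cite{Artin}. Zilber's trichotomy principle predicts that straightness plays no role here, and that any big enough family of curves remembers a field.

\begin{conjecture*}[Zilber]
A strongly minimal structure with a two-dimensional definable family of plane curves interprets an infinite field.
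\end{conjecture*}

Hrushovski refuted the general statement \cite{Hr}, but it has been confirmed for many structures of geometric origin. Over algebraically closed fields, Rabinovich \cite{Rab} treated reducts of the affine line, Hasson and Sustretov \cite{HS} treated curves, and Castle \cite{Cas} treated all dimensions in characteristic zero.

Kowalski and Randriambololona \cite{KR} posed the problem for structures interpretable in an algebraically closed valued field $\K=(K,+,\cdot,v)$, and solved it for expansions of $(K,+)$ in characteristic zero. Pinzon \cite{Pin}, and Hasson, Onshuus and Pinzon \cite{HOP}, solved it for expansions of the additive and multiplicative groups in every characteristic. Castle, Hasson and Ye \cite{CHY} then proved it for strongly minimal structures that are \emph{definable} in $\K$, meaning that the universe is a subset of some $K^n$. They also covered imaginary sorts in residue characteristic zero.

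All these results assume strong minimality. In a valued field this is a severe restriction: it already excludes the points and lines of a small ball. Here we drop the assumption and put nothing in its place. As there is then no dimension theory to rely on, we must say what a big family is.

We view a relation $I\subseteq A\times B$ as a bipartite graph. Its vertices are the \emph{points} $a\in A$ and the \emph{curves} $b\in B$.

\begin{defi}\label{defBig}
The graph $I$ is \emph{biclique-free} if for some $s$ no $s$ points lie on $s$ common curves. A \emph{labelled family} is a biclique-free graph with a map $\ell:A\sqcup B\to L$ whose fibres on the set of neighbours of a vertex are uniformly finite.

The family is \emph{big} if for every $n$ there are a vertex $c_0$ and $n$-element sets $L_1,\dots,L_n\subseteq L$ such that every element of $L_1\times\dots\times L_n$ equals $(\ell(c_1),\dots,\ell(c_n))$ for some walk $c_0,c_1,\dots,c_n$.
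\end{defi}

For the non-vertical lines in a plane, label a point by its abscissa and a line by its slope. Bigness says that we may repeatedly move along a line to a prescribed abscissa and then turn to a prescribed slope. Write $k$ for the residue field of $\K$.

\begin{thm}\label{thmMain}
Let $\K$ be an algebraically closed valued field and let $\M$ be any structure interpretable in $\K$. The following are equivalent.
\begin{enumerate}
\item $\M$ interprets an infinite field.
\item $\M$ interprets a big labelled family.
\item $\M$ interprets a field that is $\K$-definably isomorphic to $K$ or to $k$.
\end{enumerate}
\end{thm}

Labels are unnecessary when $\M$ has \emph{finite rank} (Definition \ref{defRank}). This holds whenever algebraic closure has exchange, and also for every structure definable in $\K$.

\begin{thm}\label{thmFinite}
Let $\M$ be interpretable in $\K$ and of finite rank, and let $I\subseteq M^m\times M^n$ be $\M$-definable and biclique-free. Then one of the following holds.
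\begin{enumerate}
\item $I$ is the union of an $\M$-definable graph in which curves have bounded degree and an $\M$-definable graph in which points have bounded degree.
\item $\M$ interprets a field $\K$-definably isomorphic to $K$ or to $k$. If $\M$ is definable in $\K$, this field can be taken to be $K$.
\end{enumerate}
\end{thm}

In particular the trichotomy holds for all geometric structures interpretable in $\K$, in every characteristic (Corollary \ref{corApplications}). This contains the trichotomy theorems of \cite{Pin,HOP,CHY}, which our proof does not use.

Theorem \ref{thmFinite} fails in infinite rank. Fix $\gamma>0$ and join each closed ball of radius $r$ to the closed ball of radius $r-\gamma$ containing it. The result is a forest with all degrees infinite, the free pseudoplane. It has no decomposition as in (1) and it interprets no infinite group. So something like the labels of Theorem \ref{thmMain} is needed. This forest does have a $\K$-definable decomposition as in (1), and we do not know whether that is the only obstruction for unlabelled graphs.

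The paper is organized as follows. The rest of this section collects the facts we quote. Section \ref{secRank} introduces the rank and uses it to put coordinates on a biclique-free graph.

Section \ref{secDef} treats definable structures. Coherent tuples, the detection of limits by counting intersections, and the use of a codimension one locus to bound the dimension come from \cite{Cas,CHY}. Subtracting curves to obtain varying slopes comes from \cite{HS,Pin}. The final step adapts the proof of Hrushovski's group configuration theorem, which Wang \cite{Wang} extended to generically stable types. The new point is that the majority rule for such types can do the work of strong minimality.

Section \ref{secInt} treats imaginary sorts. By coarsening the valuation we show that a walk cannot forget the lattices it meets. Since $\K$ has finite dp-rank, a long walk cannot accumulate many of them. This forces $\M$ itself to define a set of labels lying in $K^n$ or in $k^n$.

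\subsection{Preliminaries on model theory}

Our statements involve finitely many relations and pass between $\K$ and its elementary extensions. So we assume that $\K$ is saturated and that the language of $\M$ is finite. Parameter sets are small. The letter $F$ denotes a small submodel of $\K$ over which $\M$ is defined, and which we enlarge as we go. All notions computed in $\K$ are taken over $F$. The symbols $\acl$, $\dcl$ and $\tp$ refer to $\M^{eq}$, and carry a subscript when they refer to $\K^{eq}$. We write $\M(F)$ for the elements of $\M^{eq}$ defined over $F$.

Both $\K$ and $\M$ have NIP. A global type is \emph{generically stable} over a model if it is definable over that model and finitely satisfiable in it.

\begin{fact}[{\cite{Simon}; \cite[Theorem 2.2]{ACP} for (4)}]\label{factGS}
Let $p$ be generically stable over a model.
\begin{enumerate}
\item A tensor product of generically stable types is generically stable and does not depend on the order of the factors.
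\item (Majority rule.) For each $\varphi(x,y)$ there is $N$ such that, for every $b$ and every Morley sequence $a_1,\dots,a_{2N+1}$ of $p$ over the model, $\varphi(x,b)\in p$ if and only if $\varphi(a_i,b)$ holds for most $i$.
\item If $p$ is a $\K$-type generically stable over $F$, the $\M$-type of its image under an $F$-definable map to $\M^{eq}$ is generically stable over $\M(F)$.
\item If $f(c,y)$ is a definable function and $b$ realizes $p$ over $c$ and the model, then $f(c,b)$ is definable over the model, $b$, and the $p$-germ of $f(c,\cdot)$.
\end{enumerate}
\end{fact}

Item (3) follows from (2) and finite satisfiability.

\begin{fact}[{Group chunks, see \cite[Section 3]{HR}}]\label{factChunk}
Let $\pi$ be a definable type with a definable binary operation. Suppose that on independent realizations of $\pi$ the operation is associative, is definably invertible in each variable, and gives a value independent of each argument and realizing $\pi$. Then the operation extends to a type-definable group in which $\pi$ is translation invariant.
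\end{fact}

The next fact holds because $\K$ is dp-minimal and dp-rank is subadditive \cite[Chapter 4]{Simon}.

\begin{fact}\label{factDp}
For each set $Y$ interpretable in $\K$ there is $N$ with the following property. If $c\in Y$ and $J_1,\dots,J_n$ are non-constant sequences, mutually indiscernible over $C$, whose first terms lie in $\aclK(Cc)$, then $n\le N$.
\end{fact}

\subsection{Valued fields}

Let $\Oo$ be the valuation ring, $\m$ its maximal ideal and $\Gamma$ the value group. Topological terms refer to the valuation topology. By \cite{HHM}, $\K$ eliminates imaginaries down to the sorts $K$, $S_n$ and $T_n$. Here $S_n$ is the set of $\Oo$-lattices in $K^n$, and $T_n$ is the set of pairs consisting of a lattice $\Lambda$ and an element of $\Lambda/\m\Lambda$.

For a tuple $e$ from these sorts, $e^K$ denotes its field coordinates, and $\lambda(e)$ denotes $e^K$ together with all lattices occurring in $e$. We let $\dim(e/C)$ be the transcendence degree of $e^K$ over $F$ and the field coordinates of $C$. A definable set is \emph{real} if $e\mapsto e^K$ has finite fibres on it. A real set is in definable bijection with a subset of some $K^n$ \cite[Section 2]{HOP}.

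\begin{fact}[{\cite{HHM}, in particular Lemma 2.6.2}]\label{factSorts}\leavevmode
\begin{enumerate}
\item An element of $K$ lies in $\aclK(C)$ if and only if it has dimension $0$ over $C$.
\item The field $k$ is a stably embedded pure algebraically closed field. An element of $K$ or $S_n$ that is algebraic over $C\cup k$ is algebraic over $C$.
\item A definable set is $k$-internal if and only if $\lambda$ takes finitely many values on it. If $e'\in\aclK(Ce)$, then $\lambda(e')\in\aclK(C\lambda(e))$.
\end{enumerate}
\end{fact}

The following are standard consequences of quantifier elimination.

\begin{fact}\label{factLoci}
Let $c$ be a tuple from $K$, let $C\subseteq K$, and let $V$ be the Zariski locus of $c$ over $F(C)^{alg}$.
\begin{enumerate}
\item The realizations of $\tp_{\K}(c/C)$ contain a neighbourhood of $c$ in $V$. A $C$-definable set of dimension $\dim V$ containing $c$ agrees with $V$ near $c$.
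\item A non-empty definable open subset of $V$ is Zariski dense, and it carries a generically stable type of dimension $\dim V$.
\item Dimension and finiteness are definable in families of subsets of $K^n$.
\end{enumerate}
\end{fact}

For the type in (2), lift the generic type of a closed polydisc along a finite projection. The next fact is continuity of roots, applied to a finite cover supplied by Zariski's Main Theorem.

\begin{fact}\label{factOpen}
Let $f:Z\to V$ be a morphism of varieties with $V$ smooth of dimension $n$. If $z$ is isolated in its fibre and $Z$ has dimension at least $n$ at $z$, then $f$ maps each neighbourhood of $z$ onto a neighbourhood of $f(z)$.
\end{fact}

\begin{fact}[\cite{Har}]\label{factHar}
A local complete intersection is connected in codimension one. That is, any two components through a point are joined by a chain of components through that point, with consecutive ones meeting there in codimension one.
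\end{fact}

An element is \emph{infinitesimal} over a field if its value exceeds the values of all non-zero elements of that field. A tuple $c'$ is \emph{infinitesimally close} to $c$ over $C$ if $c'-c$ is infinitesimal over $F(C,c)$.

\section{Preliminaries}\label{secRank}

\subsection{A rank}

In this section $\M$ is any saturated structure, $P$ is an $\M$-interpretable set, and tuples come from $\M^{eq}$. The following is a variant of the thorn rank \cite{Adler}.

\begin{defi}\label{defRank}
A \emph{chain} of length $n$ for $a$ over $C$ consists of sets $C\subseteq C_1\subseteq\dots\subseteq C_{n+1}$ and elements $e_i\in P\cap C_{i+1}$ with $e_i\in\acl(C_ia)\setminus\acl(C_i)$. Let $\rk(a/C)$ be the supremum of the lengths of such chains. The structure $\M$ has \emph{finite rank} if, for $P=M$, the ranks of elements of $M$ are bounded.
\end{defi}

Rank does not increase when $C$ grows, and it is invariant under interalgebraicity. A tuple from $P$ has rank $0$ exactly when it is algebraic. We say that $a$ is \emph{independent} from $D$ over $C$ if $\rk(a/CD)=\rk(a/C)$.

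\begin{lemma}\label{lemRank}\leavevmode
\begin{enumerate}
\item If $\rk(a/C)$ is finite, then for any $D$ some realization of $\tp(a/C)$ is independent from $D$ over $C$.
\item $\rk(ab/C)=\rk(a/Cb)+\rk(b/C)$ when the right side is finite, and ranks of subtuples are no larger. In particular independence is symmetric.
\item If $\M$ is interpreted in $\K$ and $P$ is real, then $\rk(a/C)$ is at most the length of $a^K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a chain, choose in turn copies of $C_1,e_1,C_2,e_2,\dots$, and finally of $a$, keeping the joint type over $C$. Since $e_i\notin\acl(C_i)$, its copy can be chosen outside any small set. Choosing it outside $\acl(C_iD)$ proves (1). Choosing it outside $\aclK(C_i)$ makes $\dim(a/C_i)$ strictly decreasing, which proves (3).

For (2), take a chain for $ab$. If $e_i\in\acl(C_ib)$, then $\rk(b/C_{i+1})<\rk(b/C_i)$. Otherwise $\rk(a/C_{i+1}b)<\rk(a/C_ib)$. This gives one inequality. For the other, take a longest chain for $b$, ending in $C'$. By (1) we may assume that $a$ is independent from $C'$ over $Cb$. Now append a longest chain for $a$ over $C'b$.
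\end{proof}

\begin{lemma}\label{lemEdge}
Assume that the ranks of elements of $P$ are bounded. Let $I$ be a biclique-free graph on tuples from $P$, defined over $C$. If $(a,b)\in I$ and $a,b$ are independent over $C$, then $a$ or $b$ lies in $\acl(C)$.
\end{lemma}

\begin{proof}
Suppose $b\notin\acl(C)$. Take realizations $b_1,\dots,b_s$ of $\tp(b/Ca)$, independent over $Ca$. They are distinct, so $a\in\acl(C\bar b)$ when $s$ is large. But $\rk(\bar b/Ca)=s\rk(b/C)\ge\rk(\bar b/C)$, so $a$ is independent from $\bar b$ over $C$. Hence $a\in\acl(C)$.
\end{proof}

\subsection{Coordinates}

An edge $(a,b)$ is \emph{essential} if $a\notin\acl(Cb)$ and $b\notin\acl(Ca)$ for some $C$ over which the graph is defined. A biclique-free graph on tuples from $P$ is a labelled family, with each vertex as its own label.

\begin{prop}\label{propCoord}
Suppose $\M$ interprets a labelled family with an essential edge, whose labels are tuples from $P$. Assume that the ranks of its vertices and of the elements of $P$ are bounded. Then there are $C$, $m\ge2$ and $e,f\in P^m$ such that, over $C$:
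\begin{enumerate}
\item $(e,f)$ is an edge of a definable biclique-free graph;
\item every coordinate has rank $1$, $\rk(e)=\rk(f)=m$ and $\rk(ef)=m+1$;
\item $e_i\notin\acl(f)$ and $f_i\notin\acl(e)$ for all $i$.
\end{enumerate}
\end{prop}

\begin{proof}
Because of the labels, one end of an edge has rank $0$ over the other and any parameters exactly when it is algebraic over them. Choose $C$ and an edge $(a,b)$, essential over $C$, with $\rk(ab/C)$ minimal. We omit $C$ from the notation, and we only add to it sets independent from $ab$. By minimality:
\begin{itemize}
\item[$(*)$] if $a$ is not independent from $D$, and $b$ is independent from $D$ over $a$, then $a\in\acl(bD)$. The same holds with $a$ and $b$ exchanged.
\end{itemize}

Let $m=\rk(a)$. Take a longest chain for $a$, with $b$ independent from it over $a$. Then $\rk(a/C_1)=m$ and $\rk(a/C_2)=m-1$. By $(*)$,
\[
\rk(b)\ge\rk(b/C_2)=\rk(ab/C_2)=\rk(ab)-1 .
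\]
So $\rk(a/b)=1$. By symmetry $\rk(b/a)=1$, and therefore $\rk(b)=m$. After adding $C_1$ to $C$, the first element of the chain is an element of $P\cap\acl(a)$ of rank $1$. We arrange the same for $b$.

Build a walk $c_0,\dots,c_m$ whose edges have the type of $(a,b)$, with $c_{i+1}$ independent from $c_0$ over $c_i$, and with $c_m$ a point. By $(*)$ and induction, $c_{i-1}\in\acl(c_0c_i)$ and $\rk(c_i/c_0)=i$ for $1\le i\le m$. So we may assume that $c_m=a$ and that $c_0$ is independent from $ab$.

Choose $e_i\in P\cap\acl(c_i)$ of rank $1$. By $(*)$ with $D=\{e_i\}$ we have $c_i\in\acl(c_{i-1}e_i)$. Thus $a$ is interalgebraic over $c_0$ with $e=(e_1,\dots,e_m)$. Add $c_0$ to $C$, and find $f$ for $b$ in the same way. This gives (2). By $(*)$ we have $a\in\acl(be_i)$, so $e_i\notin\acl(b)$. By symmetry (3) holds.

The interalgebraicities are given by correspondences with bounded fibres. By the bipartite Ramsey theorem, the graph they induce on $P^m\times P^m$ is biclique-free. Finally $m\ge2$ by Lemma \ref{lemEdge}.
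\end{proof}

\section{The definable case}\label{secDef}

In this section we prove the following.

\begin{thm}\label{thmDef}
Let $\M$ be definable in $\K$. If $\M$ defines a biclique-free graph on tuples from $M$ with an essential edge, then $\M$ interprets a field $\K$-definably isomorphic to $K$.
\end{thm}

\textbf{From now on in this section we fix such an $\M$, and we compute ranks with $P=M$.} They are finite by Lemma \ref{lemRank}(3).

\subsection{Finding a family of plane curves}

Call an infinite $\M$-definable set \emph{homogeneous} if all its infinite $\M$-definable subsets have the same dimension. By compactness, an $\M$-type over $C$ whose formulas all have dimension at least $d$ has a realization of dimension at least $d$ over $C$.

\begin{lemma}\label{lemHom}
In Proposition \ref{propCoord} we can arrange that all coordinates of $e$ and $f$ lie in one homogeneous $C$-definable set $X\subseteq M$.
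\end{lemma}

\begin{proof}
Let $c=(e,f)$. We may replace $(c,C)$ by a copy of the same $\M$-type, and we may add to $C$ any set independent from $c$.

Call coordinates $x,y$ \emph{linked} if they are non-algebraic and interalgebraic over some tuple $w$. Suppose then that $y$ lies in a $C$-definable set $Y$. Take a copy $(y',w')$ of $(y,w)$ over $Cx$ which is independent from $c$ over $Cx$. Then $w'$ is independent from $c$, and we add it to $C$. Now $x$ lies in a $C$-definable set in finite correspondence with a subset of $Y$. This set has dimension at most $\dim Y$, and if $Y$ is homogeneous, it is homogeneous of the same dimension. We call this operation \emph{transfer}.

The $e_i$ are linked through $f$, and the $f_i$ through $e$. A minimal dependent set of coordinates meets both $e$ and $f$, and its members are pairwise linked. By transfer it is therefore enough to put one coordinate in a homogeneous set, and then take a finite union.

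By (3), a minimal dependent set has at least three members. Write it as $(x,y,z,w)$. Replace $(y,z,w)$ by a copy over $Cx$ independent from $c$, add $w$ to $C$, and append $y,z$ to $c$. Now $x,y,z$ are pairwise independent, and each is algebraic over the other two.

Consider all copies $(y',C')$ of $(y,C)$, and all $\M$-definable sets containing $y'$ that are defined over some $D\supseteq C'$ with $y'\notin\acl(D)$. Let $d$ be the least dimension of such a set. We may assume that it is attained by a $C$-definable set containing $y$. By transfer, $x$ and $z$ lie in $C$-definable sets $X_1$ and $X_3$ of dimension at most $d$. Let $T(x,y,z)$ be a formula over $C$, true of our triple, which implies $x\in X_1$ and $z\in X_3$, and in which any two variables leave finitely many choices for the third.

By the choice of $d$, the type $\tp(y/Cx)$ has a realization of dimension $d$ over $Cx$. By Fact \ref{factLoci} there is a generically stable $\K$-type $q$ of dimension $d$ extending $\tp(y/Cx)$. Put
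\[
X_0=\{x': \text{the formula }\exists z\,T(x',y,z)\text{ belongs to }q(y)\}.
\]
Then $x\in X_0\subseteq X_1$. By the majority rule, $X_0$ is $\M$-definable over $C$ and a Morley sequence of $q$, which we take over $Cc$. The terms of this sequence have rank $1$ over $C$, and each is non-algebraic over $Cc$ and the earlier ones. So the sequence is independent from $c$, and we add it to $C$.

Let $Y\subseteq X_0$ be infinite and $\M$-definable over $D\supseteq C$, with $\dim Y=r$. Take $x'\in Y$ of dimension $r$ over $D$, then $y'$ realizing $q$ over $Dx'$, and then $z'$ with $T(x',y',z')$. We have $\dim(x'y'z'/D)=r+d$ and $\dim(z'/D)\le d$, so $y'\notin\acl(Dz')$. But $y'$ lies in the set defined by $\exists x''\in Y\ T(x'',y,z')$, which has dimension at most $r$. Hence $r\ge d$, and $X_0$ is homogeneous.
\end{proof}

Enlarge $F$ to contain $C$, keeping $(e,f)$ independent from $\M(F)$ over $C$. \textbf{From now on we fix $X$, we put $d=\dim X$, and we name the elements of $\M(F)$.} For a tuple $c$ from $X$, the \emph{defect} is
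\[
\delta(c/C)=d\cdot\rk(c/C)-\dim(c/C).
\]
We call $c$ \emph{coherent} if $\delta(c)=0$, and we call $c\in X^n$ \emph{generic} if $\dim(c)=nd$.

\begin{lemma}\label{lemDefect}
Elements of $X$ have rank at most $1$, so $\acl$ has exchange on $X$. Defect is non-negative and additive, and every type over $C$ has a realization of defect $0$ over $C$. If $c,c'$ are independent over $C$, then $\delta(cc'/C)\ge\delta(c/C)+\delta(c'/C)$.
\end{lemma}

\begin{proof}
Suppose $x\in X$, $t\in\acl(Cx)\setminus\acl(C)$ and $x\notin\acl(Ct)$. Choose a copy with $t\notin\aclK(C)$, and then, by homogeneity, with $\dim(x/Ct)=d$. This gives $\dim(x/C)>d$, which is absurd. So ranks of elements are at most $1$. The rest follows by treating one coordinate at a time, using homogeneity and the additivity of rank and dimension.
\end{proof}

Subtuples of a coherent tuple are coherent, so for them independence in $\M$ and in $\K$ agree.

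\begin{prop}\label{propPlane}
After enlarging $F$, there is a $\emptyset$-definable biclique-free graph $R\subseteq X^2\times X^2$ of dimension $3d$ in which any three coordinates leave finitely many choices for the fourth.
\end{prop}

\begin{proof}
Choose $(e,f)$ coherent. Write $V(c/b)$ for the locus of $c$ over $F(b)^{alg}$. Suppose that $V(e/f)$ is defined over $\aclK(e)$. Then $e$ and $f$ are independent and transcendental over $\aclK(e)\cap\aclK(f)$. By Fact \ref{factLoci} their type contains a product of two infinite sets, which is impossible.

The locus $V(e/f)$ is defined over the algebraic closure of the fields of definition of the loci $V(e_1e_j/f)$. So for some $z=(e_1,e_j)$, the field of definition $\kappa$ of $V(z/f)$ is not contained in $\aclK(z)$.

Let $b$ be a maximal subtuple of $f$ with $\kappa\not\subseteq\aclK(zb)$, and let $u$ be the rest of $f$. If two coordinates of $u$ were independent over $zb$, maximality would give $\kappa\subseteq\aclK(zb)$. Hence $\rk(u/zb)=1$. Also $\rk(z/b)=2$, since otherwise $\kappa\subseteq\aclK(b)$. So $u\in X^2$. Enlarge $F$ to contain $b$, keeping it independent from $zu$ over $b$ in $\K$. Now $(z,u)$ is coherent of rank $3$, and still $\kappa\not\subseteq\aclK(z)$.

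Suppose that no formula in $\tp(z,u)$ is biclique-free. By compactness the type contains an arbitrarily large complete bipartite graph. Choosing in it two curves and then a point, we find $u'$ with $\tp(z,u')=\tp(z,u)$, $u'\notin\acl(u)$ and $z\notin\acl(uu')$. By symmetry $u'\notin\acl(zu)$. Choose $u'$ so that $(z,u,u')$ is coherent. Then
\[
V(z/u)=V(z/uu')=V(z/u'),
\]
and $u,u'$ are independent over $z$. So $\kappa\subseteq\aclK(z)$, a contradiction.

Thus $(z,u)$ lies in a biclique-free graph $R$. If a coordinate of $u$ were algebraic over $z$, then $z$ and $u$ would be independent and non-algebraic over that coordinate, contradicting Lemma \ref{lemEdge}. The same holds with $z$ and $u$ exchanged. So any three coordinates are independent, and we shrink $R$ accordingly.
\end{proof}

\textbf{From now on we fix $R$.} A \emph{flag} is a point of $R$ of dimension $3d$. Lemma \ref{lemEdge}, applied over $z$, gives:
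\begin{itemize}
\item[$(\dagger)$] if $(z,u),(w,u)\in R$ and $u\notin\acl(zw)$, then $w\in\acl(z)$. The same holds with points and curves exchanged.
\end{itemize}
What follows remains true, with the same proofs, when $F$ is enlarged.

\subsection{Intersection theory}

The first lemma is our substitute for strong minimality.

\begin{lemma}\label{lemBoundary}
Let $c\in X^n$ have rank $n$ and defect at most $1$, and assume that each coordinate of $c$ is generic. Then every set $S\subseteq X^n$ that is $\emptyset$-definable in $\M$ and contains $c$ contains a neighbourhood of $c$ in $X^n$.
\end{lemma}

\begin{proof}
By Fact \ref{factLoci} we may assume $\delta(c)=1$. Near $c$, the set $X^n$ is an irreducible variety over $F$ which is smooth at $c$, and the locus $D$ of $c$ is a divisor in it. Each polynomial over $F$ is there either zero or a unit times a power of a local equation of $D$. By quantifier elimination, in a small box $U$ around $c$ membership in $S$ is constant on $D$ and constant off $D$. So if the lemma fails, $S\cap U=D\cap U$.

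Write $c=(a,b)$, where $a$ is one coordinate, $b$ is generic and $\dim(a/b)=d-1$. Write $U=U_a\times U_b$.

\emph{Case $d\ge2$.} Let $p$ be a generically stable type of dimension $d-1$ on $U_a$ extending $\tp_\K(a/b)$. Let $\Sigma=\{b':S(x,b')\in p\}$, so that $b\in\Sigma$. By the majority rule there is an $\M$-formula $\theta$ such that $\theta(\bar a,y)$ defines $\Sigma$ for every Morley sequence $\bar a$ of $p$ of a suitable length $N$.

Take two consecutive such sequences $\bar a,\bar a'$ over $b$. As $p$ is not algebraic, $\rk(\bar a'/b\bar a)=N$. So $\tp(\bar a'/b\bar a)$ has a realization $\bar a''$ of dimension $Nd$ over $b\bar a$. The formula $\theta(\bar a'',y)$ still defines $\Sigma$, and $b$ is generic over $\bar a''$. Hence $\Sigma$ contains a neighbourhood of $b$.

Take $b'\in\Sigma\cap U_b$ generic over a model over which $p$ is defined, and let $a'$ realize $p$ over this model and $b'$. Then $(a',b')\in S\cap U$ has dimension $nd$ over $F$. So it is not in $D$, a contradiction.

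\emph{Case $d=1$.} Let $b'$ be infinitesimally close to $b$ and generic over $b$. We claim that the fibres $S_b$ and $S_{b'}$ differ by a finite set.

Let $Y$ be the smooth projective model of a one-dimensional component of the Zariski closure of $X$, and let $V$ be the locus of $b$. It is enough to consider one condition $v(g_1)\le v(g_2)$ on $Y\times V$. If $g_1$ or $g_2$ vanishes identically, the claim is clear. Otherwise $h=g_1/g_2$ is a rational map to $\mathbb P^1$. Over the smooth part of $V$ its indeterminacy locus has codimension at least two, so $h$ is a morphism along $Y\times\{b\}$. Consider the place whose valuation ring is the convex hull of $F(b)$. As $Y$ is projective, $h(y,b)$ and $h(y,b')$ have the same image under this place for every $y\in Y$. So $v(h)\le0$ holds for both or for neither, which proves the claim.

Now $(a,b')\in U\setminus D$, so $a$ lies in the finite set $S_b\setminus S_{b'}$. As $b'$ is independent from $ab$, we get $a\in\acl(b)$. This contradicts $\rk(c)=n$.
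\end{proof}

\begin{lemma}\label{lemLimit}
Let $\ba\in X^n$ be generic, and let $x$ be the first coordinate of a flag, with $\dim(x/\ba)\ge d-1$. Let $(x_1,x_2)\in X^2$ be infinitesimally close to $(x,x)$ over $\ba$, with $\rk(x_1x_2)=2$ and $\rk(x_1x_2/\ba)\le1$. Then $x\in\acl(\ba)$.
\end{lemma}

\begin{proof}
Suppose not. Neither $x_i$ is algebraic over $\ba$, since it would then equal $x$. So $(x_1,x_2)$ lies on a set $Y\subseteq X^2$, $\M$-definable over $\ba$, whose two projections are finite-to-one.

Choose flags $(z,u)$ and $(z,u')$ with $z=(x,y)$ and $\dim(yuu'/\ba x)=3d$. Then $z$ is independent from $\ba$, and $z\in\acl(uu')$ by $(\dagger)$. Hence $(\ba,u,u')$ has rank $n+4$, generic coordinates, and defect $\delta(\ba x)\le1$.

Call $w$ a \emph{base point} if infinitely many curves of $R$ pass through both $z$ and $w$. By $(\dagger)$ the base points form a finite subset of $\acl(z)$. Let $Q$ be the set of their first coordinates, so $x\in Q$. A pair in $Y\cap Q^2$ has rank at most $1$ over $\ba$, hence also over $\emptyset$. So we may remove from $Y$ a $\emptyset$-definable set of pairs of rank at most $1$ and assume $Y\cap Q^2=\emptyset$. Still $(x_1,x_2)\in Y$, so $(x,x)$ is in the closure of $Y$ but not in $Y$.

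A \emph{solution} for $(u,u')$ is a triple $\sigma=(x',x'',y')$ such that
\[
(x',x'')\in Y,\qquad (w,u)\in R,\qquad (w',u')\in R,
\]
where $w=(x',y')$ and $w'=(x'',y')$. We have $\rk(\sigma/\ba)\le2$ and $\rk(uu'/\ba\sigma)\le2$, while $\rk(uu'/\ba)=4$. So every solution is algebraic over $\ba uu'$, and there are finitely many.

\begin{claim*}
For each solution $\sigma$, all pairs close enough to $(u,u')$ have a solution close to $\sigma$.
\end{claim*}

Suppose first that $w\in\acl(\ba zu)$. Then $w'\in\acl(\ba zu)$ as well. As $u'$ is not algebraic over this set, $w'$ is a base point. Then $w\in\acl(\ba z)$, and as $u\notin\acl(\ba z)$, also $w$ is a base point. This contradicts $Y\cap Q^2=\emptyset$.

So $w\notin\acl(\ba zu)$. It follows that $(w,u)$ has rank $3$ and is independent from $\ba x$. The whole configuration has defect $\delta(\ba x)$, so by Lemma \ref{lemDefect} the tuple $(w,u)$ is coherent. Thus it is a flag, and by symmetry so is $(w',u')$. Also $x'\notin\acl(\ba x)$, so $(x',x'')$ is independent from $x$ over $\ba$. The same argument gives $\dim(x'x''/\ba)=d$.

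By Fact \ref{factLoci}, near $(\sigma,u,u')$ the set $X^7$ is a smooth variety, and each of the three conditions defines a closed subvariety of codimension $d$. Their intersection has dimension at least $4d$ there, and $\sigma$ is isolated in its fibre. Fact \ref{factOpen} proves the claim.

By Fact \ref{factOpen} again, every point close to $z$ lies on a curve close to $u$ and on a curve close to $u'$. Apply this to $(x',y)$ and $(x'',y)$, where $(x',x'')\in Y$ is close to $(x,x)$. We obtain pairs arbitrarily close to $(u,u')$ with a solution close to $(x,x,y)$, which is not a solution for $(u,u')$. By the claim these pairs have more solutions than $(u,u')$. This contradicts Lemma \ref{lemBoundary}, since the number of solutions is $\M$-definable.
\end{proof}

\begin{prop}\label{propOne}
We have $d=1$.
\end{prop}

\begin{proof}
Suppose $d\ge2$. Fix a flag $(z^0,u^0)$ with locus $\bar R$. Let $W$ be the scheme of tuples $(z_1,z_2,u,u')$ such that all four pairs $(z_i,u)$, $(z_i,u')$ lie in $\bar R$. Near $o=(z^0,z^0,u^0,u^0)$ it is cut out by $4d$ equations in a smooth variety of dimension $8d$.

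Consider a point of $W$ infinitesimally close to $o$. Its four pairs are flags. If $z_1\ne z_2$, then $z_2\notin\acl(z_1)$, because $z_2-z_1$ is infinitesimal over $F(z_1)$. The same holds for $u,u'$. So if $z_1\ne z_2$ and $u\ne u'$, then by $(\dagger)$ the pairs $(z_1,z_2)$ and $(u,u')$ are interalgebraic. In every case the point has rank at most $4$. Hence $W$ has dimension $4d$ at $o$, and is a complete intersection there.

Each of the subschemes $\{z_1=z_2\}$ and $\{u=u'\}$ contains a component of $W$ through $o$. They meet in dimension $3d<4d-1$. By Fact \ref{factHar}, some component $W'$ not contained in $\{z_1=z_2\}$ meets this subscheme in an irreducible variety $D\ni o$ of dimension $4d-1$. Neither $D$ nor $W'$ is contained in $\{u=u'\}$. So at the generic points of $W'$ infinitesimally close to $o$, the pair $(z_1,z_2)$ is generic in $X^4$.

Let $c=(z,z,u,u')$ be a generic point of $D$ infinitesimally close to $o$, and write $z=(x,y)$. As $u\ne u'$, we have $z\in\acl(uu')$ by $(\dagger)$. So $(u,u')$ has dimension $4d-1$ and rank $4$. Three of its coordinates form a generic tuple $\ba$. Since any three coordinates of $R$ determine the fourth, $c\in\acl(\ba x)$. Therefore $x\notin\acl(\ba)$ and $\dim(x/\ba)=d-1$.

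As $\ba$ is generic, every component of the fibre of $W'$ over $\ba$ has dimension $d$. So this fibre contains a generic point of $W'$ infinitesimally close to $c$ over $o$. The first coordinates $x_1,x_2$ of its $z_1,z_2$ satisfy the hypotheses of Lemma \ref{lemLimit}. Hence $x\in\acl(\ba)$, a contradiction.
\end{proof}

\subsection{A notion of tangency}

Fix a flag $(o_1,o_2,o_3,o_4)$. Choose a rational function $\tau_i$ over $F$ on the locus of $o_i$ which is \'etale at $o_i$. The values $\tau_i(o_i)$ satisfy one irreducible polynomial over $F$, and it involves all four variables. Write it as $Q(T_1^{q_1},\dots,T_4^{q_4})$, where the $q_i$ are maximal powers of the characteristic exponent. Then no partial derivative of $Q$ vanishes at our point.

Now enlarge $F$ to contain the flag. Let $\n$ be the set of infinitesimals over $F$, and let $\mu_i$ be the set of points of $X$ infinitesimally close to $o_i$. The function $\xi_i=\tau_i^{q_i}-\tau_i(o_i)^{q_i}$ maps $\mu_i$ homeomorphically onto $\n$.

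By the implicit function theorem and Fact \ref{factOpen}, $R\cap\prod\mu_i$ is a graph $\xi_2=\Phi(\xi_1,\xi_3,\xi_4)$. Here $\Phi$ is an algebraic power series over $F$ whose three linear coefficients are non-zero. Such series are regular functions on \'etale neighbourhoods of $0$, so they define continuous functions on powers of $\n$ to which Fact \ref{factOpen} applies. Reparametrizing $\xi_1,\xi_3,\xi_4$, we may assume
\[
\Phi(\xi,0,0)=\Phi(0,\xi,0)=\Phi(0,0,\xi)=\xi .
\]
Points of different $\mu_i$ with the same coordinate are now interalgebraic in $\M$. We identify $\n$ with $\mu_1$, so that $\acl$ makes sense on $\n$.

Put $x\oplus y=\Phi(x,y,0)$, which is $x+y$ plus a multiple of $xy$. Define series $s(t)$ and $g(t,x)$ by
\[
\Phi(0,s(t),t)=0,\qquad x\oplus g(t,x)=\Phi(x,s(t),t).
\]
Then $g(t,x)\in\acl(t,x)$ and $g(0,x)=g(t,0)=0$. The series $g$ is not zero, for otherwise all the curves $(s(t),t)$ would contain all the points $(x,x)$. So
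\[
g(t,x)=x^rG(t,x),\qquad r\ge1,\qquad \sigma(t):=G(t,0)\ne0,\qquad \sigma(0)=0 .
\]
We regard $\sigma(t)$ as the slope of $g(t,\cdot)$. The map $\sigma:\n\to\n$ has finite fibres, and it is onto by Fact \ref{factOpen}.

\begin{lemma}\label{lemSlopes}
Let $t_1,t_2,t_3\in\n$ be algebraically independent over $F$, and let $t\in\n$.
\begin{enumerate}
\item If $\sigma(t)=\sigma(t_1)+\sigma(t_2)$, then $t\in\acl(t_1t_2)$.
\item If $\sigma(t)=\sigma(t_1)\sigma(t_2)/\sigma(t_3)$, then $t\in\acl(t_1t_2t_3)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ba$ be $(t_1,t_2)$ in case (1) and $(t_1,t_2,t_3)$ in case (2). Take $\varepsilon\ne0$ infinitesimal over $F(\ba,t)$. We first find $h\in\acl(\ba\varepsilon)$ with $h/\varepsilon^r$ infinitesimally close to $\sigma(t)$ over $\ba t$.

In case (1), take $h=g(t_1,\varepsilon)\oplus g(t_2,\varepsilon)$. In case (2), Fact \ref{factOpen} gives an infinitesimal $\varepsilon'$ with $g(t_3,\varepsilon')=g(t_2,\varepsilon)$. This common value is transcendental over $F(\ba)$, so $\varepsilon'\in\acl(\ba\varepsilon)$ by exchange. Moreover $(\varepsilon'/\varepsilon)^r$ is infinitesimally close to $\sigma(t_2)/\sigma(t_3)$. Take $h=g(t_1,\varepsilon')$.

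The point $(t,0)$ is isolated in its fibre under $(t',x)\mapsto(G(t',x),x)$. By Fact \ref{factOpen} there is $t^*$, infinitesimally close to $t$ over $\ba$, with $g(t^*,\varepsilon)=h$. The values of $t^*$ and $\varepsilon$ are $\mathbb Q$-independent modulo those of $F$, so these elements are algebraically independent. As $g$ depends on its first variable, $h\notin\aclK(\varepsilon)$. By exchange, $t^*\in\acl(\varepsilon h)\subseteq\acl(\ba\varepsilon)$.

Now $t\ne0$ is the first coordinate of a flag over $F$. The pair $(t^*,t^*\oplus\varepsilon)$ is infinitesimally close to $(t,t)$ over $\ba$. It has rank $2$, and it has rank at most $1$ over $\ba$. Lemma \ref{lemLimit} gives $t\in\acl(\ba)$.
\end{proof}

Fix $t_3\ne0$ in $\n$. For $\alpha\in\Oo$ let $j(\alpha)$ be the finite subset of $X$ corresponding to $\sigma^{-1}(\sigma(t_3)\alpha)$. Enlarge $F$ to contain $t_3$. Then $j$ is $F$-definable in $\K$, and each member of $j(\alpha)$ is interalgebraic with $\alpha$ in $\K$. For algebraically independent $\alpha,\beta\in\Oo$, Lemma \ref{lemSlopes} says that
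\begin{equation}\label{eqAlg}
j(\alpha+\beta)\text{ and }j(\alpha\beta)\text{ are algebraic over any one member of }j(\alpha)\text{ and any one of }j(\beta).
\end{equation}
Any transcendental $\alpha$ is a sum of two independent elements. So $j(\alpha)$ is part of a coherent tuple, and has rank $1$. By exchange, the analogue of \eqref{eqAlg} holds for differences and for quotients of units.

\subsection{Finding a field}

A tuple from $\Oo$ is \emph{free} over a field if its residues are algebraically independent over the residue field of that field. This determines a generically stable type, and freeness is over $F$ unless we say otherwise. Let $H$ be the group of maps $\alpha\mapsto a\alpha+b$ with $a\in\Oo^\times$ and $b\in\Oo$. We identify its elements with the pairs $(a,b)$, and write $j(g)=(j(a),j(b))$.

\begin{prop}\label{propDcl}
After enlarging $F$, there is an $F$-definable map $J$, from free elements of $\Oo$ to $\M^{eq}$, such that $J(\alpha)$ is interalgebraic with $j(\alpha)$ in $\M$ and, for free $(\alpha,\beta)$,
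\[
J(\alpha+\beta),\ J(\alpha-\beta),\ J(\alpha\beta)\in\dcl(J(\alpha),J(\beta)).
\]
\end{prop}

\begin{proof}
Call a $\K$-definable function $c(\xi,\eta)\in\M^{eq}$ of a free tuple $(\xi,\eta)$ \emph{separated} if, after enlarging $F$, it has the form $f(U(\xi),V(\eta))$. Here $f$ is $\M$-definable, and $U,V$ are $\K$-definable with values in $\M^{eq}$, all over $F$.

In that case let $U'(\xi)$ be the germ of $f(U(\xi),\cdot)$ on the $\M$-type of $V(\eta)$. There is $N$ such that, whenever $\eta$ and $(\eta_1,\dots,\eta_N)$ are each free over $F(\xi)$,
\begin{equation}\label{eqSep}
c(\xi,\eta)\in\dcl(U'(\xi),V(\eta)),\qquad U'(\xi)\in\dcl\big(c(\xi,\eta_i),V(\eta_i):i\le N\big).
\end{equation}
The first statement is Fact \ref{factGS}(4). The second is the majority rule: two functions $f(u,\cdot)$ that agree at all the $V(\eta_i)$ have the same germ. Apply this to each variable in turn, putting the auxiliary tuples into $F$. We get constants $\xi_i,\eta_i$, free over the original base, with
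\begin{equation}\label{eqSepTwo}
c(\xi,\eta)\in\dcl\big(c(\xi,\eta_i),c(\xi_i,\eta):i\le N\big).
\end{equation}

\emph{Step 1: a separated function.} Let $(g,h,\alpha)$ be free, with $g,h\in H$, and put $z=g\alpha$. By \eqref{eqAlg}, $j(z)$ is algebraic over each of
\[
w=(j(g),j(\alpha))\qquad\text{and}\qquad w'=(j(gh^{-1}),j(h\alpha)).
\]
These have rank $3$, and together they have rank $5$. So they are independent over $j(z)$. Therefore every $\M$-conjugate of $j(z)$ over $ww'$ is algebraic over $j(z)$. The code $e$ of the finite set of these conjugates is thus interalgebraic with $j(z)$, and $e\in\dcl(ww')$.

In $\K$, the element $e$ is algebraic over $z$ and definable over $(g,h,z)$. The tuple $(g,h)$ is free over $F(z)^{alg}$, so every valued field automorphism of $F(z)^{alg}$ over $F(z)$ extends to one fixing $g$ and $h$. Hence $e=e(z)$ is an $F$-definable function of $z$. Putting $h$ into $F$ shows that $e(g\alpha)$ is a separated function of $(\alpha,g)$.

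\emph{Step 2: the map $J$.} Let $J(\alpha)$ be the germ $U'(\alpha)$ for this function. By \eqref{eqSep}, once free elements $h_1,\dots,h_N\in H$ are put into $F$, the element $J(\alpha)$ is interdefinable with $(e(h_i\alpha))_{i\le N}$. In particular it is interalgebraic with $j(\alpha)$. Applying \eqref{eqSep} to the free elements $h_ig$ shows that $J(g\alpha)$ is separated.

Similarly, given any $h_0\in H$, take the $h_i$ free over $F(h_0)$ and put all of them into $F$. Then
\begin{equation}\label{eqTransl}
J(h_0\alpha)\in\dcl(e(h_ih_0\alpha):i\le N)\subseteq\dcl(J(\alpha))\quad\text{for free }\alpha .
\end{equation}

\emph{Step 3: the operations.} Let $*$ be $+$, $-$ or $\cdot$, and let $g_\beta\in H$ be the map $\alpha\mapsto\alpha*\beta$. If $(h,\alpha,\beta)$ is free, so is $(g_\beta h^{-1},h\alpha)$. Since $\alpha*\beta=(g_\beta h^{-1})(h\alpha)$, putting $h$ into $F$ shows that $J(\alpha*\beta)$ is separated. By \eqref{eqSepTwo} it is definable over finitely many elements $J(\alpha*\beta_i)$ and $J(\alpha_i*\beta)$. By \eqref{eqTransl} these are definable over $J(\alpha)$ and $J(\beta)$.
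\end{proof}

\begin{proof}[Proof of Theorem \ref{thmDef}]
Let $\pi$ be the generically stable $\M$-type of $J(\alpha)$. Proposition \ref{propDcl} gives $\M$-definable operations on independent realizations of $\pi$. By Fact \ref{factChunk}, addition extends to an abelian group $E$, type-definable in $\M$, in which $\pi$ is translation invariant.

A definable map $\varphi$ that is additive on independent realizations of $\pi$ extends uniquely to a homomorphism on $E$, namely $r\mapsto\varphi(r+x)-\varphi(x)$ with $x$ realizing $\pi$ over $r$. Doing this in each variable extends multiplication to a relatively definable bi-additive map on $E$. It is commutative and associative, since these identities are additive in each variable and hold generically.

For $\alpha\in\Oo$ put $i(\alpha)=J(\alpha+\beta)-J(\beta)$, with $\beta$ free over $F(\alpha)$. In the same way $i:\Oo\to E$ is a $\K$-definable ring homomorphism extending $J$, and $i(1)$ is the identity of $E$. It is injective, because non-zero ideals of $\Oo$ are infinite and $\alpha\in\aclK(J(\alpha))$.

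\begin{claim*}
There is no $\K$-definable injection $\varphi:\Oo\times Y\to E$ with $Y$ infinite.
\end{claim*}

Suppose $\varphi$ is one, defined over $F$. Take $\beta\in\Oo$ transcendental, more than $|F|$ elements $y\in Y$, and $\gamma$ free over a model containing all of these. Each element $w_y=J(\gamma)+\varphi(\beta,y)$ realizes $\pi$ over $F$, so it is interalgebraic with an element of $X$. As $\beta\in\aclK(\gamma w_y)$ and $d=1$, exchange gives $w_y\in\aclK(\gamma\beta)$. There are too many $w_y$ for this, which proves the claim.

If some $r\ne0$ were killed by a non-zero element of $i(\Oo)$, then $i(\Oo)r$ would be infinite and would meet $i(\Oo)$ trivially. This contradicts the claim, so $E$ is torsion-free over $\Oo$. By the claim again, for each $r\in E$ the map $(\alpha,\beta)\mapsto i(\alpha)r-i(\beta)$ is not injective. So $i(\alpha)r=i(\beta)$ for some $\beta$ and some $\alpha\ne0$. Put $\iota(r)=\beta/\alpha$. Then $\iota:E\to K$ is an injective, relatively $\K$-definable ring homomorphism whose image contains $\Oo$.

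By compactness, $\iota$ extends to a $\K$-definable injection on an $\M$-definable set $E'\supseteq E$, on which the three relations
\[
ad=bc,\qquad (ad+bc)f=bde,\qquad acf=bde
\]
between values of $\iota$ are $\M$-definable. The map $(a,b)\mapsto\iota(a)/\iota(b)$, for $a,b\in E'$ with $b\ne0$, is onto $K$. The three relations define the preimages of equality, addition and multiplication.
\end{proof}

\section{The interpretable case}\label{secInt}

In this section we prove Theorems \ref{thmMain} and \ref{thmFinite}. \textbf{From now on $\M$ is any structure interpretable in $\K$.}

\subsection{What an edge remembers}

Let $e,e'$ lie in the same product of the sorts $K,S_n,T_n$. If $e^K\ne e'^K$, put $\dist(e,e')=\infty$. Otherwise let $\dist(e,e')$ be the least value $v(t)\ge0$ such that $t\Lambda\subseteq\Lambda'$ and $t\Lambda'\subseteq\Lambda$ for all corresponding lattices $\Lambda,\Lambda'$ of $e,e'$. This function is definable, and it vanishes exactly when $\lambda(e)=\lambda(e')$.

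We use the following construction twice. Given small models $F\subseteq F^+$, let $\Delta\le\Gamma$ be the convex subgroup of elements smaller in absolute value than every positive value of $F^+$. Let $v'$ be the corresponding coarsening of $v$, with valuation ring $\Oo'$, maximal ideal $\m'$ and residue field $k'$. Pass to a saturated elementary extension of $(\K,v')$. There $\Delta$ is still non-trivial and contains no non-zero value of $F^+$.

Let $G$ be the group of automorphisms of $(K,v')$ fixing $F$ and $k'$ pointwise. They preserve $v$, because $v$ is determined by $v'$ and a valuation on $k'$. For a tuple $e$, let $e^\circ$ consist of $e^K$ and the $\Oo'$-lattices $\Oo'\Lambda$, for $\Lambda$ occurring in $e$. Then $e^\circ=e'^\circ$ if and only if $\dist(e,e')\in\Delta$.

\begin{lemma}\label{lemOrbit}
If $e^\circ$ is defined over $F$, then $G$ fixes $e$. Otherwise the $G$-orbit of $e$ is infinite.
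\end{lemma}

\begin{proof}
Suppose $\Lambda'=\Oo'\Lambda$ is defined over $F$. It then has a basis in $F$, so $G$ acts trivially on $\Lambda'/\m'\Lambda'\cong k'^n$. Since $\m'\Lambda'\subseteq\m\Lambda\subseteq\Lambda\subseteq\Lambda'$, the group $G$ fixes $\Lambda$ and each element of $\Lambda/\m\Lambda$.

If $e^\circ$ is not defined over $F$, then by Fact \ref{factSorts}(2) for $(K,v')$ it is not algebraic over $F\cup k'$. As $k'$ is stably embedded, its $G$-orbit is infinite \cite[Appendix]{ChH}.
\end{proof}

\begin{lemma}\label{lemIsolated}
Let $Y$ be a $C$-definable set of dimension $0$, and let $a\in Y\setminus\aclK(C)$. For every $\gamma>0$, infinitely many points of $Y$ are at distance less than $\gamma$ from $a$.
\end{lemma}

\begin{proof}
Suppose that for some $\gamma$ there are at most $N$ such points. The set of $e\in Y$ having this property for some $\gamma>0$ is $C$-definable and contains $a$, so it is infinite. By saturation one $\gamma$ works for infinitely many $e$. So we have an infinite definable set $Y'$ of dimension $0$, each of whose points is within distance less than $\gamma$ of at most $N$ points of $Y'$.

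We reduce to simpler sorts, as in \cite{HHP}. The set $Y'$ is an image of a subset of some $K^n$. Naming coordinates one at a time, we make some non-algebraic $e\in Y'$ algebraic over a single $\xi\in K$, through a formula $\varphi(e,\xi)$. The set $\varphi(e,K)$ is a Boolean combination of balls algebraic over $e$ \cite{Holly}, and $e$ is algebraic over these balls. Naming them one at a time, we make $e$ interalgebraic with one non-algebraic ball. This ball is not a point, since $\dim Y'=0$. Either it is algebraic over its radius, or we name the radius. Thus a subset of $Y'$ is in definable finite correspondence with an infinite definable subset $Z$ of $\Gamma$, $K/\Oo$ or $K/\m$.

Let $F=F^+$ be a model over which $\gamma$ and all of this are defined. By the description of definable subsets of $\Gamma$ and $K$, the set $Z$ contains all but finitely many points of one of
\[
\gamma_0+\Delta,\qquad (x_0+\Oo')/\Oo,\qquad (x_0+\Oo)/\m,
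\]
with $\gamma_0,x_0$ defined over $F$. These sets are fixed pointwise by $G$. So more than $|F|$ points $e\in Y'$ have a finite $G$-orbit. By Lemma \ref{lemOrbit}, infinitely many of them have the same $e^\circ$. Their mutual distances lie in $\Delta$, hence are less than $\gamma$, a contradiction.
\end{proof}

\begin{prop}\label{propEdges}
Let $I$ be a biclique-free graph interpretable in $\K$ over $C$. Let $c,c'$ be adjacent vertices with $c'\notin\aclK(Cc)$.
\begin{enumerate}
\item If $\dim(c'/Cc)>0$, then $c\in\aclK(Cc'c^K)$.
\item If $\dim(c'/Cc)=0$, then $\lambda(c)\in\aclK(C\lambda(c'))$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Otherwise take many distinct conjugates $c_1,\dots,c_s$ of $c$ over $Cc'c^K$. They are all adjacent to $c'$, so $c'$ is algebraic over $Cc_1\dots c_s$. But they all have field coordinates $c^K$, so $\dim(c'/Cc_1\dots c_s)=\dim(c'/Cc)>0$.

(2) By Fact \ref{factSorts}(3) it is enough to show $\lambda(c)\in\aclK(Cc')$. Suppose not. Choose a model $F$ over which $C$ and $c'$ are defined but $\lambda(c)$ is not. Choose $F^+\supseteq F$ over which $c$ is defined.

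If $c^\circ$ were defined over $F$, some $c_0$ defined over $F$ would satisfy $\dist(c,c_0)\in\Delta$. This distance is a value of $F^+$, so it would be $0$, and $\lambda(c)=\lambda(c_0)$. Hence $c$ has an infinite $G$-orbit by Lemma \ref{lemOrbit}.

On the other hand, by Lemma \ref{lemIsolated} infinitely many neighbours of $c$ are at a distance in $\Delta$ from $c'$. By Lemma \ref{lemOrbit}, $G$ fixes all of them. So they are adjacent to every vertex in the orbit of $c$, and $I$ is not biclique-free.
\end{proof}

\subsection{Long walks}

\textbf{In this subsection we fix a big labelled family interpretable in $\M$.} Let $N$ bound the dimension of the set of vertices, and let it also be as in Fact \ref{factDp} for this set. For a walk $c_0,c_1,\dots$ write $\ell_i=\ell(c_i)$. By the definition of a labelled family,
\begin{equation}\label{eqLabels}
c_{i+1}\in\aclK(c_i\ell_{i+1})\qquad\text{and}\qquad c_i\in\aclK(c_{i+1}\ell_i).
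\end{equation}

\begin{lemma}\label{lemRuns}
For every $n$ there are a vertex $c_0$ and non-algebraic generically stable $\K$-types $p_1,\dots,p_n$ such that every realization of $p_1\otimes\dots\otimes p_n$ is the sequence of labels of a walk from $c_0$, and one of the following holds.
\begin{itemize}
\item[$(K)$] Every $p_i$ has positive dimension.
\item[$(k)$] Every $p_i$ lies on a $k$-internal set.
\end{itemize}
\end{lemma}

\begin{proof}
Take $n'$ much larger than $n$ and $N$. By bigness, compactness and Ramsey's theorem there are a vertex $c_0$ and $n'$ non-constant sequences of order type $\omega+\omega$, mutually indiscernible over $Fc_0$, such that every choice of one term from each is the sequence of labels of a walk from $c_0$.

Let $C$ consist of $F$, $c_0$ and the first halves of the sequences. Let $\ell_i$ be the first term of the second half of the $i$th sequence, and take a walk with these labels. The type of $\ell_i$ over $C$ and the other labels is non-algebraic and finitely satisfiable in $C$. In particular the tuples $\ell_i^K$ are independent over $C$. We compute dimensions over $C$.

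Put $\Phi_i=\dim(c_i)-\dim(\ell_i)$, an integer between $0$ and $N$. By \eqref{eqLabels} we have $\dim(c_ic_{i+1})=\dim(c_i)+\dim(\ell_{i+1})$. Hence
\[
\Phi_{i+1}-\Phi_i=\dim(\ell_i)-\dim(c_i/c_{i+1})\ge0 .
\]
If $\dim(\ell_i)>0=\dim(\ell_{i+1})$, then $\dim(c_i/c_{i+1})=0$ by Proposition \ref{propEdges}(2), and the inequality is strict. This happens at most $N$ times. So there is a long interval of indices on which the labels either all have positive dimension or all have dimension $0$.

Suppose they have positive dimension. Take $n$ consecutive indices, and let $c$ be the preceding vertex. Name $c$ and the coordinates of these $n$ labels that are not in $K$. Extend the parameters to a model over which the field coordinates of the labels keep their dimension. By Fact \ref{factLoci}, the sequences of labels of walks from $c$ contain a product of open subsets of the loci of these labels. Choosing generically stable types on those open sets gives $(K)$.

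Suppose they have dimension $0$. By Proposition \ref{propEdges}(2) and Fact \ref{factSorts}(3), all the $\lambda(\ell_i)$ in the interval are algebraic over $C$ and its last vertex. By Fact \ref{factDp}, $\lambda$ is constant along all but $N$ of the corresponding sequences. So there are $n$ consecutive indices whose sequences lie in $k$-internal sets. Their second halves are mutually indiscernible over $C$ and the preceding vertex $c$. Hence every choice of one term from each is the sequence of labels of a walk from $c$. Their average types are generically stable and give $(k)$.
\end{proof}

So far the good behaviour of the labels is visible only in $\K$. The next proposition shows that $\M$ sees it too. Call a set \emph{tame} if it is real, in case $(K)$, or $k$-internal, in case $(k)$.

\begin{prop}\label{propTame}
In Lemma \ref{lemRuns}, all but at most $2N+2$ of the types $p_i$ contain a tame set that is interpretable in $\M$.
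\end{prop}

\begin{proof}
Enlarge $F$ so that $c_0$ is defined over it and all the $p_i$ are generically stable over it. Suppose the proposition fails. Then there is a set $\Omega$ of $N+1$ indices less than $n$, no two of them consecutive, such that for $i\in\Omega$ no $\M$-interpretable set in $p_i$ is tame.

Let $i\in\Omega$. By compactness, the $\M$-type of $p_i$ over any small set has an infinite sequence of distinct realizations with the following property. In case $(K)$ they all have the same field coordinates. In case $(k)$ they have pairwise distinct values of $\lambda$.

Choose such sequences $J_i$ one after another, each over $\M(F)$ and the previous ones. Every choice of one term from each $J_i$ realizes the $\M$-type of $\bigotimes_{i\in\Omega}p_i$ over $\M(F)$. By Ramsey's theorem we may also assume that the $J_i$ are mutually indiscernible over $F$ in $\K$.

For $i\in\Omega$ let $\ell_i$ be the first term of $J_i$. Let the other $\ell_i$ realize the product of their types $p_i$ over $F$ and all the sequences. By Fact \ref{factGS}, the tuple $(\ell_1,\dots,\ell_n)$ realizes the $\M$-type of $p_1\otimes\dots\otimes p_n$ over $\M(F)$. The existence of a walk from $c_0$ with given labels is an $\M$-formula. So there is a walk $c_0,\dots,c_n$ with these labels.

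\emph{Case $(K)$.} Let $C$ consist of $F$, the $\ell_i$ for $i\notin\Omega$, and the $\ell_i^K$ for $i\in\Omega$. The $J_i$ are mutually indiscernible over $C$, and all the vertices have dimension $0$ over $C$. We claim that $c_i\in\aclK(Cc_{i+1})$ for $1\le i<n$.

For $i\notin\Omega$ this is \eqref{eqLabels}. For $i\in\Omega$, the label $\ell_{i+1}$ realizes $p_{i+1}$ over $F$ and the other labels, so $\dim(c_{i+1}/Fc_i)>0$. Proposition \ref{propEdges}(1) gives $c_i\in\aclK(c_{i+1}c_i^K)\subseteq\aclK(Cc_{i+1})$.

Thus the first terms of all $N+1$ sequences are algebraic over $Cc_n$. This contradicts Fact \ref{factDp}.

\emph{Case $(k)$.} We claim that $\lambda(c_i)\in\aclK(\lambda(c_{i+1}))$ for $1\le i<n$. For $i\notin\Omega$, the tuple $\lambda(\ell_i)$ is defined over $F$, and we apply \eqref{eqLabels} and Fact \ref{factSorts}(3). For $i\in\Omega$, the vertex $c_{i+1}$ is non-algebraic of dimension $0$ over $Fc_i$, and we apply Proposition \ref{propEdges}(2).

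Thus $\lambda(\ell_i)\in\aclK(c_n)$ for all $i\in\Omega$. The sequences $\lambda(J_i)$ are non-constant, so this again contradicts Fact \ref{factDp}.
\end{proof}

\subsection{Proof of Theorems \ref{thmMain} and \ref{thmFinite}}

\begin{proof}[Proof of Theorem \ref{thmMain}]
Clearly (3) implies (1). The non-vertical lines over an infinite field show that (1) implies (2). Assume (2).

Apply Lemma \ref{lemRuns} and Proposition \ref{propTame} with $n$ large. There are $N+1$ consecutive indices whose types lie on one tame set $P$ interpretable in $\M$. Enlarge $F$ so that everything is defined over it, and take a walk whose labels realize $p_1\otimes\dots\otimes p_n$ over $F$. Each of its vertices is non-algebraic over the previous one.

Suppose that within these $N+1$ indices each vertex is algebraic in $\K$ over the next. Then the last vertex makes $N+1$ labels algebraic. These labels begin mutually indiscernible Morley sequences, which contradicts Fact \ref{factDp}. So some edge with both labels in $P$ is essential.

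In case $(K)$, consider the labelled family formed by the vertices with labels in $P$. Since $P$ is real, all ranks computed with respect to $P$ are bounded by Lemma \ref{lemRank}(3). By Proposition \ref{propCoord}, $\M$ interprets a biclique-free graph on $P^m\times P^m$ with an essential edge. The set $P$ with this graph is, up to a definable bijection, a structure definable in $\K$. By Theorem \ref{thmDef} it interprets $K$.

In case $(k)$, let $c$ be the vertex preceding our $N+1$ indices. Consider the vertices on walks from $c$ of length at most $N+1$ whose subsequent labels are in $P$. They form a set interpretable in $\M$, which is $k$-internal by \eqref{eqLabels} and Fact \ref{factSorts}(3). The graph induced on it has an essential edge, and is definable in the pure field $k$ up to a definable bijection.

Extend $k$ to an algebraically closed valued field and apply Theorem \ref{thmDef} there. We find that this graph interprets an infinite field. By Poizat's theorem \cite{Poizat}, an infinite field interpretable in $k$ is definably isomorphic to $k$.
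\end{proof}

\begin{proof}[Proof of Theorem \ref{thmFinite}]
If $I$ has no essential edge, compactness gives (1). So suppose it has one. If $\M$ is definable in $\K$, apply Theorem \ref{thmDef}.

In general, apply Proposition \ref{propCoord} with $P=M$, and label each vertex of the resulting graph by its first coordinate. Since $e\in\acl(fe_1)$ and $f\in\acl(ef_1)$, shrinking the graph makes it a labelled family. We check that it is big.

Take a walk $c_0,\dots,c_n$ whose edges have the type of $(e,f)$, with each step independent from the past over the current vertex. Its labels $\ell_1,\dots,\ell_n$ have rank $1$ and are independent over $c_0$. Replace $\ell_1$ by an infinite independent set of realizations of its type over $c_0$ and the other labels. The other labels remain independent over this set, so we can do the same with $\ell_2$ over everything chosen so far, and so on. Every choice of one element from each of the resulting sets has the type of $(\ell_1,\dots,\ell_n)$ over $c_0$. So the family is big, and Theorem \ref{thmMain} applies.
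\end{proof}

\subsection{Some consequences}

\begin{corollary}\label{corApplications}
Let $\M$ be interpretable in $\K$. Then $\M$ interprets $K$ or $k$ in each of the following cases.
\begin{enumerate}
\item $\M$ is geometric, for instance strongly minimal, and defines a family of plane curves of dimension at least $2$ in which each curve has infinite intersection with only finitely many others.
\item $\M$ interprets a generalized $n$-gon, $n\ge3$, with all degrees infinite, for instance an infinite projective plane.
\item $\M$ interprets an infinite ring without zero divisors, not necessarily associative.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) By exchange the rank is the usual dimension. The incidence graph is biclique-free by uniform finiteness. A generic point on a generic curve gives an essential edge, so alternative (1) of Theorem \ref{thmFinite} fails.

(2) Fix an edge $\{c,c'\}$. Let $A$ and $B$ be the sets of vertices at distance $n$ from $c$ and from $c'$ respectively. Label $a\in A$ by the neighbour of $c'$ on the shortest path from $c'$ to $a$, and label $B$ symmetrically. For $b\in B$, the labelling maps the neighbours of $b$ in $A$ bijectively onto the neighbours of $c'$ other than $c$. The symmetric statement holds for $a\in A$. So this family is big.

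(3) The curves $y=mx+c$, with labels $x$ and $m$, form a big family.
\end{proof}

Finally, for the groups studied in \cite{Pin,HOP}, and for all definable subgroups of algebraic groups, one non-affine curve suffices.

\begin{corollary}
Let $G$ be a $\K$-definable subgroup of an algebraic group. Let $Y\subseteq G$ be a one-dimensional $\K$-definable set whose Zariski closure is not a finite union of cosets. Then $(G,\cdot,Y)$ interprets $K$.
\end{corollary}

\begin{proof}
Let $Y'$ be the set of $y\in Y$ for which only finitely many $h\in G$ satisfy both $yh\in Y$ and $|Y\cap Yh^{-1}|=\infty$. The graph $\{(a,b)\in G^2:ab\in Y'\}$ contains no infinite complete bipartite subgraph, so it is biclique-free by compactness. If $Y'$ is infinite, independent generic elements $a\in G$ and $ab\in Y'$ give an essential edge, and Theorem \ref{thmDef} applies.

Let $y\in Y$ be generic over $F$ on a one-dimensional component $V$ of the closure of $Y$ that is not a coset. We show that $y\in Y'$, so that $Y'$ is infinite. The elements $h$ with $Y\cap Yh^{-1}$ infinite carry one curve component to another. So they lie in finitely many cosets of dimension at most one, defined over $F$. If $y\notin Y'$, then for an irreducible one-dimensional coset $Z$ among these, $yZ$ is a component of the closure of $Y$, and hence is defined over $F$. For $h\in Z(F)$ we get $V=yZh^{-1}$, which is a coset. This is a contradiction.
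\end{proof}

\end{document}
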